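\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\RO}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\rk}{\mathrm{rank}}
\newcommand{\bt}{\mathrm{bit}}
\newcommand{\share}{\mathsf{share}}
\setlist{itemsep=2pt}

\title{Simple, constant-round broadcast against a\\ strongly adaptive corrupt majority}
\author{Claude}
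\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a Byzantine broadcast protocol that takes an expected constant number of rounds even when $99\%$ of the parties are corrupted by a strongly adaptive adversary. Such an adversary can read a message, corrupt its author, and retract the message before it is delivered.
More generally, if at least $h$ of the $n$ parties stay honest, the protocol takes $O((n/h)^2)$ rounds in expectation.
It uses a plain public-key infrastructure, private channels and a random oracle. It needs no trusted dealer and no bound on the adversary's sequential speed.
To our knowledge, all earlier sublinear-round protocols against this adversary rely on time-lock puzzles.
The protocol combines a cleaning step, which deletes only corrupted parties, with a common coin that is delocalized over the survivors: it cannot be suppressed unless $h$ more parties are deleted.
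\end{abstract}

\tableofcontents

\section{Introduction}

Many cryptographic protocols are written as though the parties share a broadcast channel. On a point-to-point network that channel must be emulated. A sender distributes a message, and all honest parties must output the same thing even if the sender and many others lie~\cite{LSP82}. The number of rounds this takes is paid again at each use of the channel.

With digital signatures, the protocol of Dolev and Strong~\cite{DS83} tolerates any number $t<n$ of corruptions in $t+1$ rounds, and no deterministic protocol is faster. Randomization does much better when most parties are honest. By alternating votes with a common coin built from secret sharing, one obtains an expected constant number of rounds for $t<n/3$~\cite{FM97} and, with signatures, for $t<n/2$~\cite{KK06}.

This approach runs into trouble once most parties are corrupt, because a secret that the honest parties can reconstruct alone can also be reconstructed by the adversary. Garay, Katz, Koo and Ostrovsky~\cite{GKKO07} and Fitzi and Nielsen~\cite{FN09} go beyond $t=n/2$, but their round complexity is at least linear when $t=0.51n$. Chan, Pass and Shi~\cite{CPS20} gave the first sublinear-round protocol in this regime. Wan, Xiao, Shi and Devadas~\cite{WXSD20} then achieved $O((n/h)^2)$ expected rounds, where $h=n-t$. Both works use trusted key generation to elect a small committee or a leader. Neither withstands a \emph{strongly adaptive} adversary, who can wait for the winner to speak, corrupt it, and retract what it said.

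The known remedy is to hide messages in time-lock puzzles~\cite{WXDS20,SLM23}. Such puzzles are also the tool with which Alexandru et al.~\cite{ALP25} remove trusted key generation. They require an assumption about how much sequential computation the adversary can perform during a round. Without an assumption of this kind, we know of no sublinear-round protocol against a strongly adaptive adversary who corrupts $51\%$ of the parties, even with trusted setup and a random oracle.

Our main contribution is a constant-round protocol that needs neither a timing assumption nor trusted key generation. Our strategy resembles one from a different area, the work of Ivkov and Schramm~\cite{IS26} on robust approximate message passing. They delete rows and columns of a corrupted matrix until its top eigenvector is \emph{delocalized}, meaning that no small set of coordinates carries much of it. The deletions are charged to the adversary's budget, and an ordinary iteration started from the delocalized vector is then robust. Our protocol acts similarly on a matrix of pairwise trust, with a common coin in place of the eigenvector.

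\subsection{Setup \& Definitions}

\subsubsection{Network model}

There are $n$ parties, named $1,\dots,n$, who communicate in synchronous rounds over private authenticated channels. \emph{Time $r$} is the moment after the messages of round $r$ are delivered. The security parameter is $\lambda$. Both $n$ and the length of the sender's message are polynomial in $\lambda$, and $n<2^\lambda$.

The parties have a \emph{plain public-key infrastructure} (PKI): before the protocol, each posts one verification key of its choice. The signature scheme is perfectly correct, has deterministic verification, and is existentially unforgeable under chosen-message attack. Everyone can query a random oracle $\RO:\{0,1\}^*\to\{0,1\}^\lambda$. Corrupted parties may choose their keys after querying $\RO$ and seeing all other keys.

\subsubsection{Corruption model}

\begin{definition}[Strongly adaptive adversary, cf.~\cite{ACD19}]
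In each round, the adversary first sees all messages addressed to corrupted parties. It may then corrupt further parties, one at a time. On corrupting a party it learns that party's entire history, and it may erase or replace that party's messages \emph{of the current round}. It may corrupt at most $t=n-h$ parties in total, where $h\ge1$ is known to the protocol.
\end{definition}

A party is \emph{uncorrupted} until the adversary corrupts it, and \emph{honest} if it is never corrupted.

\subsubsection{Byzantine broadcast}

\begin{definition}[Broadcast]
A designated sender has a message, and each party outputs a message or $\bot$ and halts. An execution is \emph{consistent} if all honest parties have the same output. It is \emph{valid} if, whenever the sender is honest, all honest parties output its message. Its number of rounds is the time at which the last honest party halts.
\end{definition}

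\subsection{Results}

\begin{theorem}[Informal version of Theorem~\ref{thm:main}]\label{thm:informal}
For all $1\le h\le n$ there is a polynomial-time broadcast protocol in the model above with the following guarantees against every polynomial-time strongly adaptive adversary.
\begin{itemize}
\item It is consistent and valid except with negligible probability.
\item Its expected number of rounds is $O((n/h)^2)$.
\item For every $\delta>0$, it halts within $O\big((n/h)^2+(n/h)\log\frac1\delta\big)$ rounds, except with probability $\delta$ plus a negligible term.
\end{itemize}
\end{theorem}

Thus the expected number of rounds is constant when any constant fraction of the parties is honest, and it is $o(n)$ whenever $h=\omega(\sqrt n)$. The bound equals the one that~\cite{WXSD20} obtain against a weaker adversary with trusted keys.

\begin{remark}[Public channels]
Privacy of the channels is used in one step, the dealing of shares. Private channels can be emulated over authenticated ones by non-committing encryption~\cite{CFGN96}. In the random oracle model this is non-interactive and needs only trapdoor permutations~\cite{Nie02}. We work with private channels and do not reprove the emulation.
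\end{remark}

\subsection{Discussion}

Our protocol resembles~\cite{IS26} in cleaning, delocalizing and then iterating. We use none of its lemmas, and nothing here is spectral. Our cleaning tools, the trust graph and the procedure we call a cast, are due to~\cite{WXSD20}; we prove the variants we need.

Several other components are also known. Ranking candidates by jointly dealt secrets comes from~\cite{FM97,KK06}. Using a high sharing threshold to force many parties to abort together appears in coin tossing with a broadcast channel~\cite{BOO10}. Certifying a sharing by signed receipts and opened shares is from~\cite{DXT25}, and checking a sharing by re-encoding it is from~\cite{CT05}. The new ingredient is a coin that works under a corrupt majority \emph{without} a broadcast channel, together with a rule that forces even the corrupted survivors to follow it.

The coin can be biased, as it must be by Cleve's theorem~\cite{Cle86}. We only limit how often a favorable outcome can be suppressed. We also use the standard definition of broadcast. We do not claim the stronger property, studied in~\cite{CGZ23}, that the adversary cannot base its decision to corrupt the sender on the sender's message. Secrecy is central to our approach. When the adversary sees all internal states, Efron~\cite{Efr26} shows that Byzantine agreement needs $\Omega(t^2/(n\log n))$ rounds.

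Two questions remain. The lower bound of~\cite{GKKO07} is $\Omega(n/h)$ rounds, so for $h=o(n)$ there is a quadratic gap. Our proof also relies on the random oracle, and we do not give a construction in the standard model.

\subsection{Technical Overview}

The protocol runs in epochs of $O(n/h)$ rounds. Each epoch tosses a coin and takes a vote.

\subsubsection{Cleaning}

Each party $u$ keeps a symmetric $0/1$ matrix, the adjacency matrix of its \emph{trust graph}. The principal minor on the honest parties is always complete. If a party fails to deliver an admissible message when one is due, its row and column are deleted within $O(n/h)$ rounds. Honest parties need not agree on the set $V_u(r)$ of survivors at time $r$, but their views interlace: $V_v(r+1)\subseteq V_u(r)$.

Cleaning alone does not beat $t+1$ rounds, since the adversary can spoil each vote by sacrificing one party. The same holds if we add a coin that depends on a single leader.

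\subsubsection{A delocalized coin}

Every party shares a secret using a polynomial of degree $t$. The adversary's shares reveal nothing, and the honest parties cannot reconstruct the secret alone. They do not need to. The dealer publishes the shares of all parties it has already deleted, which the adversary knows anyway. Every other holder must later reveal its share or be deleted. Reconstruction therefore fails only if $h$ \emph{new} rows are deleted, and this can happen fewer than $n/h$ times.

The parties do not agree on which dealers to count. So each party fixes a list of dealers, called its \emph{ticket}, before any secret is revealed. Hashing the listed secrets gives the ticket a random rank and a random bit. The coin is the bit of the ticket with the smallest rank. With probability at least $1/2$, this ticket is one that every honest party counts. Corrupting its owner after the reveal achieves nothing, because the secrets are held by others.

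\subsubsection{Forcing the vote}

A party decides when all survivors cast the same vote, so corrupted survivors must be made to follow the coin too. We admit a vote if it could have been computed from a set of parties lying between $V_u(\tau+j)$ and $V_u(\tau-j)$. Here $\tau$ is a fixed earlier time, and the \emph{slack} $j$ grows by one each round. By interlacing, a vote admissible for one honest party is admissible for all of them one round later. Cleaning therefore never deletes an honest party. When the coin is favorable and few rows are deleted, only one bit is admissible at any slack, and everyone decides.

\section{Preliminaries}

Throughout, we set
\[
t=n-h,\qquad N=\lfloor n/h\rfloor,\qquad d=3N,\qquad B=d+1,\qquad E=8N+32\lambda+1.
\]

\subsection{Public messages}

A \emph{public message} consists of a signer, a tag, a content and a signature. Tags come from a fixed list of polynomial size, and they specify the session and the step of the protocol. Contents have a fixed polynomial bound on their length. Anything else is discarded. An uncorrupted party signs at most one content per tag.

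For each signer and tag, a party \emph{holds} the first two distinct contents that it sees. This includes messages it signs itself and signed messages quoted inside messages it holds. It forwards each newly held message to everyone in the next round. It has \emph{exposed} $x$ if it holds two contents signed by $x$ under one tag. These rules give the following property.

\begin{quote}
\textbf{Relay.} Suppose $u$ and $v$ are uncorrupted and running through round $r+1$, and $u$ holds a message signed by $x$ at time $r$. Then at time $r+1$, $v$ holds that message or has exposed $x$.
\end{quote}

In particular, a party exposed by $u$ is exposed by $v$ one round later. An \emph{accusation} of $w$ is a public message with tag $(\mathsf{accuse},w)$ and empty content.

\subsection{Trust graphs}

\begin{definition}[Trust graph, cf.~\cite{WXSD20}]
Party $u$ starts from the complete graph on $[n]$ and cleans it as follows.
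\begin{enumerate}
\item Delete every exposed party. Delete the edge $\{a,b\}$ if $u$ holds an accusation of one endpoint by the other.
\item Repeatedly delete vertices with fewer than $h-1$ neighbors.
\item Keep the connected component of $u$.
\end{enumerate}
We write $G^-_u(r)$ for the result at time $r$ before $u$ makes its accusations of that time, and $G_u(r)$ for the result afterwards. The vertex set of $G_u(r)$ is $V_u(r)$.
\end{definition}

To handle adaptive corruptions, we state our deterministic lemmas for any large set of parties that have followed the protocol so far.

\begin{definition}[Live and sound sets]
A set $H$ of at least $h$ parties is \emph{live until $r$} if its members are uncorrupted at time $r$, none has halted before time $r$, and no signature of a member has been forged by time $r$. It is \emph{sound until $r$} if, in addition, no member accuses a member at any time up to and including $r$.
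\end{definition}

\begin{lemma}[Interlacing]\label{lem:interlace}
Every trust graph has diameter less than $d$. If $H$ is sound until $r$, then $H$ is a clique in $G_u(r)$ for all $u\in H$. If $H$ is also live until $r+1$, then for all $u,v\in H$,
\[
G_v(r+1)\subseteq G^-_v(r+1)\subseteq G_u(r).
\]
\end{lemma}

\begin{proof}
On a shortest path of length $\ell$, the vertices in positions $0,3,6,\dots$ have disjoint closed neighborhoods, each of size at least $h$. Hence $\lfloor\ell/3\rfloor+1\le N$, and so $\ell<d$.

In $G_u(r)$ and $G_v^-(r+1)$, step 1 deletes no vertex or edge of the clique $H$. Each member keeps at least $h-1$ neighbors, so the clique also survives steps 2 and 3. By Relay, whatever $u$ deletes in step 1 at time $r$, $v$ deletes at time $r+1$. Step 2 returns the largest subgraph of minimum degree at least $h-1$, so it preserves inclusions. Step 3 selects the component containing $H$ in both graphs. This proves the second inclusion. The first holds because $v$'s own accusations only delete more.
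\end{proof}

Within an epoch that starts at time $\tau_0$, we call $\tau_k=\tau_0+kB$ the $k$th \emph{tick}. For a slack $j\in\{0,\dots,d\}$, define
\[
\Out_u^j(k)=V_u(\tau_k-j),\qquad \In_u^j(k)=V_u(\tau_k+j).
\]
At slack $0$ both equal $V_u(\tau_k)$. Let $H$ be sound until the latest time involved, and let $u,v\in H$. Lemma~\ref{lem:interlace} gives
\begin{gather}
\Out_u^j(k)\subseteq\Out_v^{j+1}(k)\quad\text{and}\quad \In_v^{j+1}(k)\subseteq\In_u^j(k)\qquad(j<d),\label{eq:slack}\\
V_v(\tau_{k+1})\subseteq\In_u^j(k)\subseteq\Out_u^j(k)\subseteq V_v(\tau_{k-1})\qquad(j\le d).\label{eq:sandwich}
\end{gather}

\subsection{Delocalized sharings}

Let $\F$ be the field of size $2^\lambda$, and identify the parties with distinct nonzero elements of $\F$. Tuples are encoded injectively. Fix an epoch $e$ and a dealer $i$.

A \emph{commitment} is a vector $C$ of $n$ strings of length $\lambda$. An \emph{opening of $C$ at $x$} is an element $z\in\F$ with $\RO(\share,e,i,x,z)=C[x]$. To \emph{decode} $C$ from openings at $t+1$ positions, interpolate a polynomial $f$ of degree at most $t$ through them~\cite{Sha79}. Return $f(0)$ if $f(x)$ opens $C$ at $x$ for every $x\in[n]$, and return $0$ otherwise.

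A \emph{receipt} is a public message with tag $(\mathsf{receipt},e)$ that lists pairs $(i,C)$, at most one for each dealer $i$.

\begin{definition}[Certificates and delocalization]\label{def:cert}
A \emph{certificate} of dealer $i$ consists of a commitment $C$, a set $K\subseteq[n]$ of \emph{holders}, a receipt signed by each $x\in K$ that lists $(i,C)$, and an opening of $C$ at each $x\notin K$. It is \emph{delocalized with respect to $S\subseteq[n]$} if $|K\setminus S|<h$.
\end{definition}

If a certificate is delocalized with respect to $S$, then its own openings, together with openings from the holders in $S$, cover at least $n-(h-1)=t+1$ positions. This is enough to decode.

\section{Making Broadcast Robust to a Corrupt Majority}

In this section we describe the protocol and prove the following theorem.

\begin{theorem}[Broadcast under a corrupt majority]\label{thm:main}
Run Algorithm~\ref{alg:main} against a strongly adaptive adversary. Suppose that the adversary and the parties together make at most $Q$ oracle queries. Suppose also that a signature of an uncorrupted party is forged with probability at most $\eta_{\mathrm{sig}}$. Put
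\[
\eta=\eta_{\mathrm{sig}}+(Q^2+2n^3EQ)\,2^{-\lambda}.
\]
\begin{enumerate}
\item The execution is consistent and valid with probability at least $1-\eta-\exp(-\lambda)$.
\item For each integer $m\ge8N$, it takes at most $11B(m+2)$ rounds with probability at least $1-\eta-\exp(-m/32)$.
\item Its expected number of rounds is at most $11B\big(4N+2+\eta(E+1)\big)$.
\end{enumerate}
\end{theorem}

For a polynomial-time adversary, $\eta_{\mathrm{sig}}$ is negligible, since a reduction can guess which party's signature will be forged. Since $B\le4N$, Theorem~\ref{thm:informal} follows.

\subsection{Cleaning by casts}

All required messages are sent by the following procedure, a variant of TrustCast~\cite{WXSD20}. Casts are launched only at ticks, and they are the only source of accusations. They last $d<B$ rounds, so casts launched at different ticks do not overlap.

\begin{algorithm}[Cast]\label{alg:cast}\leavevmode

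\noindent\textbf{Input:} A source $x$, a tag and a launch time $T$. Each party $u$ has sets $A_u^0,\dots,A_u^d$ of \emph{admissible} contents, fixed by time $T$.

\noindent\textbf{Operation:}
\begin{itemize}
\item At time $T$, the source signs its content.
\item At time $T+j$, for $j=1,\dots,d$, party $u$ is \emph{satisfied} if it holds a content in $A_u^j$ signed by $x$ under this tag. If it is not satisfied, it accuses each of its neighbors in $G_u^-(T+j)$ whose distance from $x$ in that graph is at most $j-1$.
\end{itemize}

\noindent\textbf{Output:} If $x\in V_u(T+d)$, then $u$ \emph{records} the content it holds from $x$ at time $T+d$.
\end{algorithm}

A cast is \emph{compatible for $H$} if $A_u^j\subseteq A_v^{j+1}$ for all $u,v\in H$ and $j<d$, and a source $x\in H$ signs a content in $A_x^0$.

\begin{lemma}[Casts deliver or delete]\label{lem:cast}
Let $H$ be sound until $T$ and live until $r$, where $T\le r\le T+B$. Suppose all casts launched at $T$ are compatible for $H$. Then $H$ is sound until $r$.

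Moreover, suppose $r=T+B$ and a source $x$ lies in $V_u(T+B)$ for some $u\in H$. Then all members $v\in H$ record the same content from $x$, and it lies in $A_v^d$.
\end{lemma}

\begin{proof}
Fix one of the casts, with source $x$. If $x\in H$, then $x$ itself is always satisfied. For any $u\in H$ that is not satisfied at time $T+j$, we claim that
\begin{equation}\label{eq:far}
\text{$G_u(T+j)$ has no path of length at most $j$ from $u$ to $x$.}
\end{equation}
Indeed, $u\ne x$. The second vertex of such a path would be a neighbor of $u$ within distance $j-1$ of $x$ in $G_u^-(T+j)$, and $u$ has just accused it.

\textbf{Soundness.} Suppose $H$ is sound until $T+j-1$, and suppose for contradiction that $u\in H$ accuses $w\in H$ at time $T+j$ in this cast. Then $u$ is not satisfied. Also $x$ is a vertex of $G_u^-(T+j)$, so $u$ has not exposed $x$.

If $w=x$, or if $j\ge2$ and $w$ was satisfied at time $T+j-1$, then $w$ held a content in $A_w^{j-1}\subseteq A_u^j$ at that time. By Relay, $u$ now holds it and is satisfied, which is a contradiction.

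Otherwise, the distance from $w$ to $x$ in $G_w(T+j-1)$ is at least $j$. For $j=1$ this is because $w\ne x$, and for $j\ge2$ it follows from~\eqref{eq:far}. By Lemma~\ref{lem:interlace}, the distance is also at least $j$ in the subgraph $G_u^-(T+j)$. So $u$ does not accuse $w$, again a contradiction.

\textbf{Records.} Suppose $x\in V_u(T+B)$. By Lemma~\ref{lem:interlace}, $x\in V_v(T+d)$ for all $v\in H$. The graph $G_v(T+d)$ has diameter less than $d$, so~\eqref{eq:far} shows that $v$ is satisfied at time $T+d$. Since $v$ has not exposed $x$, it holds exactly one content, which lies in $A_v^d$. All these contents are relayed to $u$ by time $T+B$. As $u$ has not exposed $x$, they are equal.
\end{proof}

\subsection{A delocalized coin and the voting iteration}

We now give the rest of the protocol. Each instruction is carried out by every party, and $u$ denotes the party that checks admissibility. A party that cannot carry out an instruction skips it.

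\begin{algorithm}[Coin of epoch $e$]\label{alg:coin}\leavevmode

\noindent\textbf{Input:} The epoch number $e\ge1$ and its ticks $\tau_0,\dots,\tau_{11}$.

\noindent\textbf{Operation:}
\begin{itemize}
\item \emph{Deal (time $\tau_0$).} Party $i$ draws a uniform polynomial $f_i$ of degree at most $t$ and sets $C_i[x]=\RO(\share,e,i,x,f_i(x))$. It privately sends $(C_i,f_i(x))$ to each party $x$.

\item \emph{Acknowledge (time $\tau_0+1$).} Party $x$ signs a receipt. It lists each pair $(i,C_i)$ for which $i$ sent a correct opening at $x$.

\item \emph{Certify (time $\tau_2$).} Party $i$ casts a certificate for $C_i$. Its holders are the parties in $V_i(\tau_2)$ from which $i$ holds a receipt listing $(i,C_i)$. A content is admissible at slack $j$ if it is a certificate of $i$ with $K\subseteq\Out_u^j(2)$.

\item \emph{Ticket (time $\tau_5$).} Party $y$ casts the set $D_y=V_y(\tau_4)$. A set $D$ is admissible at slack $j$ if $\In_u^j(4)\subseteq D\subseteq\Out_u^j(4)$.

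\item \emph{Reveal (time $\tau_8$).} Party $x$ casts its receipt, together with an opening at $x$ of each commitment listed in it. Any content of this form is admissible at every slack.
\end{itemize}

\noindent\textbf{Output (time $\tau_{10}$):} Party $u$ is \emph{alarmed at slack $j$} if $|\Out_u^j(1)\setminus\In_u^j(9)|\ge h$. For each slack $j$ at which it is not alarmed, and each $y\in\Out_u^j(7)$, it decodes the recorded commitments of the dealers $i\in D_y$ to values $s_i$. It then sets
\[
\rho_y=\big(e,y,(i,s_i)_{i\in D_y}\big),\qquad \rk(y)=\RO(\mathsf{rank},\rho_y),\qquad \bt(y)=\text{the first bit of }\RO(\mathsf{bit},\rho_y).
\]
Ranks are compared as integers.
\end{algorithm}

\begin{algorithm}[Broadcast]\label{alg:main}\leavevmode

\noindent\textbf{Input:} The sender's message.

\noindent\textbf{Operation:} Epoch $0$ starts at time $0$ and lasts $4B$ rounds.
\begin{itemize}
\item At time $\tau_0$, the sender casts its message. Every content is admissible.
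\item At time $\tau_3$, each party casts a vote that is admissible for itself at slack $0$. At slack $j$, the vote $1$ is admissible if the sender is in $\Out_u^j(2)$. The vote $0$ is admissible if the sender is not in $\In_u^j(2)$.
\end{itemize}
Epochs $e=1,\dots,E$ follow, each lasting $11B$ rounds. A party's \emph{previous vote} is the vote recorded from it in epoch $e-1$.
\begin{itemize}
\item At time $\tau_0$, if $u$ is undecided and all parties in $V_u(\tau_0)$ have previous vote $b$, then $u$ \emph{decides} $b$. It completes this epoch and then halts.
\item Run Algorithm~\ref{alg:coin}.
\item At time $\tau_{10}$, each party casts a vote that is admissible for itself at slack $0$. Write $O=\Out_u^j(7)$ and $I=\In_u^j(7)$. The vote $c$ is admissible at slack $j$ if at least one of the following holds.
\begin{enumerate}[label=(V\arabic*)]
\item Every party in $I$ has previous vote $c$.
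\item Some party in $O$ has previous vote $c$. In addition, either $u$ is alarmed at slack $j$, or some $y\in O$ has $\bt(y)=c$ and $\rk(y)\le\rk(y')$ for all $y'\in I$.
\end{enumerate}
\end{itemize}
All parties halt by the end of epoch $E$.

\noindent\textbf{Output:} The message recorded from the sender, if the party decided $1$ and has such a record. Otherwise $\bot$.
\end{algorithm}

The random oracle enters the analysis through the next definition. We say that a share $f_i(x)$ has \emph{leaked} once $x$ is corrupted or $i$ has published the share in its certificate. When a party queries $\RO$ to check an opening supplied by the adversary, we count the query as the adversary's.

\begin{definition}[Regular executions]\label{def:regular}
An execution is \emph{regular until $r$} if none of the following has happened by time $r$.
\begin{itemize}
\item \emph{Forgery.} A signature of an uncorrupted party is forged.
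\item \emph{Collision.} Two distinct queried strings have the same hash.
\item \emph{Late preimage.} A string first queried after time $\tau_8$ of some epoch hashes to an entry of a commitment that was recorded in that epoch by a party uncorrupted at $\tau_8$.
\item \emph{Guess.} For some epoch $e$ and dealer $i$, the adversary makes one of two queries. It queries $(\share,e,i,x,f_i(x))$ for an unleaked share, or it queries a rank or bit string of epoch $e$ that lists the pair $(i,f_i(0))$. The query counts only if it is made by time $\tau_8$ of epoch $e$, while $i$ is uncorrupted and at most $t$ shares of $f_i$ have leaked.
\end{itemize}
\end{definition}

\begin{proposition}[Executions are regular]\label{prop:regular}
The whole execution is regular with probability at least $1-\eta$.
\end{proposition}

We prove this in Appendix~\ref{app:oracle}.

For a commitment $C$ of dealer $i$ in epoch $e$, define its \emph{committed value} $\val(i,C)$ as follows. Suppose there is a polynomial $f$ of degree at most $t$ such that, for every $x$, the string $(\share,e,i,x,f(x))$ was queried by time $\tau_8$ and hashes to $C[x]$. Then $\val(i,C)=f(0)$. Otherwise $\val(i,C)=0$. In the absence of collisions $f$ is unique, so the committed value is determined at time $\tau_8$.

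The next claim says that the coin is available unless many rows were deleted. Its proof is at the end of this subsection.

\begin{claim}[No alarm implies delocalization]\label{clm:avail}
Suppose that the execution is regular until $\tau_{10}$, that $H$ is sound until $\tau_{10}$, and that all earlier casts are compatible for $H$. Let $u\in H$ not be alarmed at slack $j$, and let $y\in\Out_u^j(7)$.

Then all members of $H$ record the same ticket $D_y$, and the same commitment $C_i$ for each $i\in D_y$. Moreover, $u$ can decode each of these commitments, and it obtains $s_i=\val(i,C_i)$.
\end{claim}

\begin{proposition}[Cleaning spares live parties]\label{prop:sound}
Suppose the execution is regular until $r$ and $H$ is live until $r$. Then $H$ is sound until $r$, and every cast launched by time $r$ is compatible for $H$.
\end{proposition}

\begin{proof}
We use induction over the ticks. By Lemma~\ref{lem:cast}, it suffices to show that the casts launched at a tick $T$ are compatible, given that $H$ is sound until $T$ and all earlier casts are compatible.

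For the sender's cast and the reveals, admissibility does not depend on the party or the slack. For certificates, tickets and the votes of epoch $0$, the inclusion $A_u^j\subseteq A_v^{j+1}$ follows from~\eqref{eq:slack}. In each of these cases, a source in $H$ signs a content that is admissible for itself at slack $0$.

It remains to consider the votes of an epoch $e\ge1$. By~\eqref{eq:sandwich}, the sets $O$ and $I$ of any member lie in $V_v(\tau_0)$ for all $v\in H$. By Lemma~\ref{lem:cast}, all members therefore agree on the previous votes of the parties in these sets.

\textbf{Some vote is admissible.} At slack $0$ we have $O=I$. If the previous votes in this set are unanimous, then (V1) applies. Otherwise both bits occur among them. Then (V2) admits both bits if $u$ is alarmed. If $u$ is not alarmed, Claim~\ref{clm:avail} lets it compute all the ranks, and (V2) admits the bit of a party of smallest rank.

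\textbf{Admissibility transfers.} Pass from party $u$ at slack $j$ to party $v$ at slack $j+1$. By~\eqref{eq:slack}, $O$ can only grow and $I$ can only shrink. This preserves (V1) and the first condition of (V2).

If $v$ is alarmed, the second condition of (V2) holds. If $v$ is not alarmed, then by~\eqref{eq:slack} neither is $u$. By Claim~\ref{clm:avail}, they compute the same ranks and bits on $\Out_u^j(7)$. So the same $y$ witnesses (V2) for $v$.
\end{proof}

\begin{lemma}[Decisions persist]\label{lem:persist}
Suppose the execution is regular, and $H$ is live, until the end of an epoch $e\ge1$. If some $u\in H$ decides $b$ at the start of epoch $e$, then every member that decides at that time decides $b$. If $e<E$, every member still undecided decides $b$ at the start of epoch $e+1$.
\end{lemma}

\begin{proof}
Proposition~\ref{prop:sound} lets us apply Lemmas~\ref{lem:interlace} and~\ref{lem:cast}. Every $v\in H$ has $u\in V_v(\tau_0)$ and records the previous vote $b$ from $u$. This gives the first statement.

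For every $v\in H$ and every slack $j$, we have
\[
\varnothing\ne\In_v^j(7)\subseteq\Out_v^j(7)\subseteq V_u(\tau_0).
\]
All parties in these sets have previous vote $b$, so the vote $1-b$ satisfies neither (V1) nor (V2). By Lemma~\ref{lem:cast}, $v$ records the vote $b$ from every party in $V_v(\tau_{11})$. Time $\tau_{11}$ is the start of epoch $e+1$.
\end{proof}

We close this subsection with the deferred proof.

\begin{proof}[Proof of Claim~\ref{clm:avail}]
Since $y\in V_u(\tau_6)$, Lemma~\ref{lem:cast} gives a common ticket $D_y\subseteq\Out_u^d(4)\subseteq V_u(\tau_3)$. The same lemma then gives a common certificate for each $i\in D_y$. Its set of holders satisfies
\[
K\subseteq\Out_u^d(2)\subseteq V_u(\tau_1)\subseteq\Out_u^j(1).
\]
Because $u$ is not alarmed and $\In_u^j(9)\subseteq V_u(\tau_9)$, the certificate is delocalized with respect to $V_u(\tau_9)$.

Let $x\in K\cap V_u(\tau_9)$. Party $u$ has recorded an admissible reveal from $x$. The receipt quoted there has the same content as the receipt of $x$ quoted in the certificate, since otherwise $u$ would have exposed $x$. So the reveal contains an opening of $C_i$ at $x$. Hence $u$ has openings at $t+1$ positions and can decode.

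Suppose the interpolated polynomial $f$ passes the decoding check. There are no late preimages, so all $n$ strings $(\share,e,i,x,f(x))$ were queried by time $\tau_8$. Thus $s_i=f(0)=\val(i,C_i)$.

Suppose instead that the check fails. If a polynomial $f'$ as in the definition of $\val$ existed, each opening would equal $f'(x)$, because there are no collisions. Then $f=f'$ and the check would pass. So no such $f'$ exists, and $s_i=0=\val(i,C_i)$.
\end{proof}

\subsection{Convergence of the iteration}

Fix an epoch $e\ge1$, and let $H^*$ be the set of parties uncorrupted at its tick $\tau_8$. No reveal of this epoch has yet been sent by these parties. We call the epoch \emph{void} if it is never run, or the execution is not regular until $\tau_8$, or $H^*$ is not live until $\tau_8$.

If the epoch is not void, then $H^*$ is sound until $\tau_8$ by Proposition~\ref{prop:sound}. In this case define
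\[
\cO=\bigcup_{u\in H^*}\Out_u^d(7),\qquad \cI=\bigcap_{u\in H^*}\In_u^d(7),
\]
so that $H^*\subseteq\cI\subseteq\cO$. Let $b^*$ be the previous vote of the lowest-numbered member of $H^*$.

By~\eqref{eq:sandwich} and Lemma~\ref{lem:cast}, each $y\in\cO$ has a common ticket $D_y$, and each $i\in D_y$ has a common commitment $C_i$. Define $\rho_y$, $\rk(y)$ and $\bt(y)$ as in Algorithm~\ref{alg:coin}, with $s_i=\val(i,C_i)$. The sets $\cO$ and $\cI$, the bit $b^*$ and the strings $\rho_y$ are all determined at time $\tau_8$.

Let $y^*$ be the member of $\cI$ of smallest rank, with ties broken by party number. The epoch is \emph{lucky} if $\rk(y^*)=\min_{y\in\cO}\rk(y)$ and $\bt(y^*)=b^*$. It is \emph{favorable} if it is void, or $|\cO\setminus\cI|\ge h$, or it is lucky.

\begin{lemma}[Favorable epochs are frequent]\label{lem:favorable}
Each epoch is favorable with probability at least $1/4$, conditioned on which earlier epochs were favorable.
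\end{lemma}

\begin{proof}
Condition on the execution up to time $\tau_8$, and on the values of $\RO$ at all rank and bit strings of earlier epochs. This determines which earlier epochs were favorable. We may assume that the epoch is not void and that $|\cO\setminus\cI|<h$. Since $|\cI|\ge h$, we have $|\cI|>|\cO|/2$.

\textbf{The ranks and bits are fresh.} Fix $i\in H^*$. Every $x\in H^*$ lies in $V_i(\tau_2)$ and has sent a receipt listing $(i,C_i)$. So $x$ is a holder, and its share was not published. Only shares of parties outside $H^*$ have leaked, and there are at most $t$ of these. Dealer $i$ computed all $n$ entries of $C_i$ itself, so $\val(i,C_i)=f_i(0)$.

Each ticket $D_y$ with $y\in\cO$ is admissible at slack $d$ for any $u\in H^*$. Hence $D_y\supseteq\In_u^d(4)\supseteq H^*$, and $\rho_y$ lists $(i,f_i(0))$. No guess has occurred, so the adversary has queried neither $(\mathsf{rank},\rho_y)$ nor $(\mathsf{bit},\rho_y)$. Uncorrupted parties make no rank or bit queries for this epoch before $\tau_{10}$.

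\textbf{The probability of luck.} These $2|\cO|$ strings are distinct, so their hashes are conditionally independent and uniform. By symmetry, the smallest rank in $\cO$ is attained in $\cI$ with probability at least $|\cI|/|\cO|>1/2$. Independently of the ranks, $\bt(y^*)=b^*$ with probability $1/2$.
\end{proof}

The next lemma is the counterpart of the filtering argument of~\cite{IS26}: either the iteration succeeds, or the adversary pays in deleted rows.

\begin{lemma}[Agreement or deletion]\label{lem:dichotomy}
Let $H$ be the set of honest parties, and let $z\in H$. Suppose that the execution is regular, and that $H$ is live until the end of a favorable epoch that is not void. Then at least one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item $|V_z(\tau_0)\setminus V_z(\tau_{11})|\ge h$.
\item Every $u\in H$ records the vote $b^*$ from all parties in $V_u(\tau_{11})$.
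\end{enumerate}
\end{lemma}

\begin{proof}
Suppose (a) fails. Applying~\eqref{eq:sandwich} to $H^*$ gives $\cO\subseteq V_z(\tau_0)$ and $\cI\supseteq V_z(\tau_8)\supseteq V_z(\tau_{11})$. Therefore $|\cO\setminus\cI|<h$, and the epoch is lucky.

Applying~\eqref{eq:sandwich} to $H$ gives $\Out_u^j(1)\subseteq V_z(\tau_0)$ and $\In_u^j(9)\supseteq V_z(\tau_{11})$. So no honest party is alarmed at any slack. By Claim~\ref{clm:avail}, honest parties compute the ranks and bits defined above.

Let the vote $c$ be admissible for $u\in H$ at some slack. The corresponding sets satisfy $\cI\subseteq I\subseteq O\subseteq\cO$.
\begin{itemize}
\item If (V1) holds, then $c=b^*$, because $H^*\subseteq I$.
\item If (V2) holds with witness $y$, then $\rk(y)\le\rk(y^*)$, because $y^*\in I$. The epoch is lucky, so the two ranks are equal. Party $u$ queried both and there are no collisions, so $y=y^*$. Hence $c=\bt(y^*)=b^*$.
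\end{itemize}
Only $b^*$ is admissible, and Lemma~\ref{lem:cast} gives (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $H$ be the set of honest parties. Let $e^*$ be the index of the $N$th favorable epoch. By Lemma~\ref{lem:favorable}, $\mathbb{E}[e^*]\le4N$. For $m\ge8N$, a Chernoff bound gives
\begin{equation}\label{eq:tail}
\Pr[e^*>m]\le\Pr\big[\mathrm{Bin}(m,\tfrac14)\le m/8\big]\le\exp(-m/32).
\end{equation}
For the next three paragraphs, assume that the execution is regular and $e^*<E$.

\textbf{Termination.} We show that all honest parties decide by the start of epoch $e^*+1$. If one of them decides by the start of epoch $e^*$, apply Lemma~\ref{lem:persist} to the earliest such decision. Otherwise $H$ is live until the end of epoch $e^*$.

In that case no epoch $e\le e^*$ is void. Indeed, suppose some member of its set $H^*$ had halted before $\tau_8$. Apply Lemma~\ref{lem:persist} to $H^*$ and the first member to halt. It shows that all of $H^*\supseteq H$ had decided by the start of epoch $e$, contrary to our assumption.

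Fix $z\in H$. The sets $V_z(r)$ are decreasing and contain $H$. So alternative (a) of Lemma~\ref{lem:dichotomy} holds in at most $\lfloor(n-h)/h\rfloor=N-1$ epochs. Hence (b) holds in one of the first $N$ favorable epochs, and all honest parties decide at the start of the following epoch.

\textbf{Validity.} If the sender is honest, it belongs to every set $\In_u^j(2)$ of epoch $0$, so only the vote $1$ is admissible there. By Lemma~\ref{lem:cast}, every honest party records the sender's message and decides $1$ at the start of epoch $1$.

\textbf{Consistency.} Applying Lemma~\ref{lem:persist} to the earliest honest decision shows that all honest parties decide the same bit. If it is $0$, they all output $\bot$. Suppose it is $1$. Then the sender lies in $V_u(B)$ for some $u\in H$. Otherwise, by~\eqref{eq:sandwich}, only the vote $0$ would be admissible in epoch $0$, and every honest party would decide $0$. By Lemma~\ref{lem:cast}, all honest parties recorded the same message from the sender, and they output it.

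\textbf{Probabilities.} Item 1 follows from Proposition~\ref{prop:regular} and~\eqref{eq:tail} with $m=E-1$. In a regular execution, all honest parties halt by the end of epoch $e^*+1$; this is immediate when $e^*\ge E$. Such an execution takes at most $4B+11B(e^*+1)\le11B(e^*+2)$ rounds. Every execution takes at most $11B(E+1)$ rounds. Items 2 and 3 follow.

\textbf{Runtime.} A party holds and forwards at most two messages per signer and tag, and each has polynomial length. Cleaning, decoding and the admissibility tests all take polynomial time.
\end{proof}

\appendix

\section{Regularity of Executions}\label{app:oracle}

\begin{proof}[Proof of Proposition~\ref{prop:regular}]
We bound the four events of Definition~\ref{def:regular}. A forgery has probability at most $\eta_{\mathrm{sig}}$, and a collision has probability at most $Q^22^{-\lambda}$.

\textbf{Late preimages.} In each epoch, the uncorrupted parties record at most $n^2$ commitments, each with $n$ entries. These are fixed by time $\tau_8$. The answer to a later fresh query is uniform. Over all queries and epochs, the probability of a late preimage is therefore at most $n^3EQ\,2^{-\lambda}$.

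\textbf{Guesses.} Fix an epoch $e$ and a dealer $i$, and draw $f_i$ before the execution begins. Stop the execution after time $\tau_8$ of epoch $e$, when $i$ is corrupted, or just before a $(t+1)$st share of $f_i$ leaks, whichever comes first.

Consider a second experiment in which $C_i$ consists of $n$ independent uniform strings. Parties $i$ and $x$ treat $C_i[x]$ as the hash of $(\share,e,i,x,f_i(x))$. All other queries are answered by an independent random oracle. When $f_i(x)$ leaks, that oracle is reprogrammed to return $C_i[x]$ on this string.

The two experiments can be coupled to agree until the adversary queries $(\share,e,i,x,f_i(x))$ for an unleaked share, which is itself a guess. Hence a guess for $(e,i)$ has the same probability in both.

In the second experiment, the adversary's view depends on $f_i$ only through the leaked shares. Indeed, an uncorrupted recipient always accepts its share from $i$. Nothing else that it sends by time $\tau_8$ depends on the value of that share.

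The values of $f_i$ at any $t+1$ distinct points are independent and uniform. So, given the adversary's view at the time of a query, $f_i(0)$ is uniform in $\F$, and so is each unleaked share. A query names at most one candidate for one of these values, and is correct with probability $2^{-\lambda}$.

A union bound over queries, epochs and dealers shows that a guess has probability at most $nEQ\,2^{-\lambda}$. The four bounds sum to at most $\eta$.
\end{proof}

\end{document}
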